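\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{The Brunet--Derrida correction for super-Brownian motion with competition in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the front of one-dimensional super-Brownian motion in a space-time white-noise environment of strength $\sigma$, with growth rate $a$ and logistic competition at a carrying capacity of order $N$. In a constant environment, the finiteness of $N$ lowers the speed by order $(\log N)^{-2}$. This was predicted by Brunet and Derrida and proved by Mueller, Mytnik and Quastel. We show that every $\sigma>0$ changes this law: for $a>\sigma^4/24$, the front moves at speed
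\[
\sqrt{2a-\frac{\sigma^4}{12}}-\frac{3\sigma^2+o(1)}{4\log N}\qquad(N\to\infty).
\]
The proof reduces the problem to a directed polymer in a strip. The constant is then identified through the directed landscape and the current of the open exclusion process.
\end{abstract}

\vspace{1em}
{\bf Key words:} Superprocesses in random environment, Stochastic KPP equation, Brunet--Derrida correction, Directed polymers, Directed landscape

\vspace{1em}
Throughout, $p_t$ is the heat kernel of $\frac12\Delta$ on $\R$, $P_t$ is its semigroup, $\la f,g\ra=\int fg\,dx$, and $\|\cdot\|_k$ is the norm of $L^k(P)$. The letter $C$ stands for constants that may change from line to line. Unless indicated, they do not depend on $N$ or $L$.

\section{Introduction}

Super-Brownian motion describes a large population whose members move and reproduce independently. In one dimension its density solves a stochastic heat equation with noise coefficient $\sqrt u$. Mytnik \cite{Myt} let the reproduction depend on a spatially correlated random environment. Nakashima \cite{Nak} treated an environment that is independent from site to site, and obtained from branching random walks in random environment the equation
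\begin{equation}\label{nak}
\partial_tu=\tfrac12\Delta u+\sqrt{\gamma u+\sigma^2u^2}\,\dot W ,
\end{equation}
where $\dot W$ is space-time white noise and $\sigma^2=2\beta^2$ in his notation. The term $\gamma u$ is demographic noise and the term $\sigma^2u^2$ is environmental noise. For correlated environments, persistence and local extinction have recently been studied in \cite{CRZ,HXX}.

Once growth and competition are added, such a population invades empty space, and the basic quantity is the speed of invasion. Without environment, the equation is the KPP equation with branching noise \cite{MT,Tri,Kli}. Brunet and Derrida \cite{BD} discovered that its speed is very sensitive to demographic noise. If the growth rate is $a$ and the carrying capacity is of order $N$, the speed is
\begin{equation}\label{bd}
\sqrt{2a}\,\Big(1-\frac{\pi^2+o(1)}{2(\log N)^2}\Big).
\end{equation}
Mueller, Mytnik and Quastel \cite{MMQ} proved this for a class of stochastic KPP equations, and B\'erard and Gou\'er\'e \cite{BG} proved the analogous law for branching random walks with selection. Finer predictions were made in \cite{BDMM}, and several of them were established for a particle model in \cite{Mai}.

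In this paper we find the law that replaces (\ref{bd}) when both noises of (\ref{nak}) are present. The correction is of order $1/\log N$, however weak the environment is. Its coefficient is explicit and does not depend on the growth rate.

\section{The model and its speed}

We consider
\begin{equation}\label{main}
\partial_tu=\tfrac12\Delta u+au-u^2+\sqrt{\frac uN+\sigma^2u^2}\;\dot W,\qquad t>0,\ x\in\R .
\end{equation}
The multiple $\gamma Nu$ solves (\ref{nak}) with growth rate $a$ and competition coefficient $1/(\gamma N)$. By a solution we mean a nonnegative continuous weak solution, on some filtered probability space, such that
\begin{equation}\label{mom}
\sup_{t\le T,\,x\in\R}E[u(t,x)^k]<\infty\qquad\text{for all }T,k>0 .
\end{equation}
Solutions exist by Lemma \ref{exist}. The position of the front is
\[
R_t=\sup\{x:u(t,x)>0\}.
\]

{\bf Assumption A:} We have $\sigma>0$ and $a>\sigma^4/24$. The initial function $u_0$ is nonnegative, bounded and continuous, it vanishes on a right half-line, and $\liminf_{x\to-\infty}u_0(x)>0$.

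\vspace{.5em}
Put
\[
v=\sqrt{2a-\sigma^4/12}.
\]

\begin{thm}\label{thm}
Let Assumption A hold and let $\ve>0$. There is $N_0$ such that, for all $N\ge N_0$, every solution of (\ref{main}) satisfies
\[
\lim_{t\to\infty}P\left(\Big|\frac{R_t}{t}-\Big(v-\frac{3\sigma^2}{4\log N}\Big)\Big|>\frac{\ve}{\log N}\right)=0 .
\]
\end{thm}

{\bf Remark:} Here is an informal explanation of the formula. Ahead of the bulk, the density decays like $e^{-vx}$. Competition matters where $u$ is of order $1$, and demographic noise matters where $u$ is of order $1/N$. In between lies a strip of width $L=v^{-1}\log N$ in which the equation is almost linear. This picture is due to Brunet and Derrida \cite{BD}.

For $\sigma=0$, confinement to the strip lowers the growth rate by $\pi^2/(2L^2)$, which gives (\ref{bd}). For $\sigma>0$, the linear equation describes a directed polymer, with growth rate $a-\sigma^4/24$ on the line \cite{ACQ}. The polymer crosses the strip in a time of order $L^{3/2}$, and loses a free energy of order $L^{1/2}$ in that time. The loss per unit time turns out to be $3\sigma^2/(4L)$. Dividing by $v$ converts it into the loss of speed.

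{\bf Remark:} The closest earlier theorem is that of \cite{MMQ}, which has no environment. We know of no earlier result on this correction in a space-time random environment. A link between fronts with multiplicative noise and the KPZ equation was proposed on physical grounds in \cite{TRCS}, in a study of the wandering of the front. Corrections of order $1/L$ to growth rates of KPZ type go back to \cite{KM}, and formulas for the KPZ equation on an interval with Neumann conditions are given in \cite{Bar}. Directed landscapes in restricted domains appear in \cite{ACS,DZ}. Our duality combines those of \cite{Nak} and \cite{HT}, and the use of oriented percolation follows \cite{MT}. We never use pathwise uniqueness, which fails already for super-Brownian motion \cite{PN}.

{\bf Remark:} The theorem confines $R_t/t$ to a window of width $o(1/\log N)$. We do not prove that $R_t/t$ converges for fixed $N$, and we do not treat the fluctuations of $R_t$.

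\section{Proof of Theorem \ref{thm}}

The argument has three steps:
\begin{enumerate}[i)]
\item A representation of solutions through the linear equation, and estimates for that equation in a strip.
\item The upper bound, by a drift estimate for an exponential moment of $u$.
\item The lower bound, by duality and oriented percolation.
\end{enumerate}
The estimates for the linear equation are proved in Section \ref{facts}.

The function $\hat u$ defined by $u(t,x)=\sigma^4\hat u(\sigma^4t,\sigma^2x)$ solves (\ref{main}) with $(a,\sigma,N)$ replaced by $(a\sigma^{-4},1,N\sigma^6)$. We may therefore take $\sigma=1$ from now on, so that
\[
a=\frac1{24}+\frac{v^2}2 .
\]

\subsection{The linear equation}

Let $\xi$ be a space-time white noise. For $r<s$, let $Z(r,y;s,x)$ be the fundamental solution of
\[
\partial_sZ=\tfrac12\Delta Z+\tfrac1{24}Z+Z\xi .
\]
We use the following facts, for which we refer to \cite{AJRS}.
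\begin{enumerate}[(Z1)]
\item $Z$ is positive and continuous, satisfies the Chapman--Kolmogorov equation, and depends only on the noise between times $r$ and $s$. Moreover $E[Z]=e^{(s-r)/24}p_{s-r}(x-y)$, and $\|Z\|_k\le C_{k,T}\,p_{s-r}(x-y)$ for $s-r\le T$.
\item The law of $Z$ is invariant under translations and under reflections of space and time. For $c\in\R$, the field
\[
Z_c(r,y;s,x)=e^{c(x-y)+c^2(s-r)/2}Z(r,y+cr;s,x+cs)
\]
is the fundamental solution for the sheared noise, so it has the law of $Z$. In particular, for fixed $r<s$, the field $Z(r,y;s,x)/p_{s-r}(x-y)$ is stationary in $(y,x)\in\R^2$.
\item There are polymer measures $Q_{r,y}^{s,x}$ on continuous paths $B$ from $(r,y)$ to $(s,x)$, whose finite-dimensional densities are normalized products of $Z$. They increase stochastically with $y$ and $x$. The kernel $Z(r,\cdot\,;s,\cdot)$ is totally positive.
\end{enumerate}
For a closed interval $I$, put
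\[
Z^I(r,y;s,x)=Z(r,y;s,x)\,Q_{r,y}^{s,x}(B\text{ stays in }I).
\]
This is the fundamental solution with Dirichlet conditions on $\partial I$. Indeed, if the path is restricted only at finitely many times, the chaos kernels are those of Brownian motion restricted at the same times. Along refining partitions, the partition functions decrease to $Z^I$ and the kernels decrease to those of killed Brownian motion.

Write
\[
I_L=[-L/2,L/2],\qquad J=[-1/2,1/2],\qquad \ell=\sqrt{L/2}.
\]
We need three statements about $Z$.

\begin{lem}\label{unif}
For each $S\ge1$ there is a random variable $A_S$ such that, for all $x,y\in\R$,
\[
\Big|\log Z(0,y;S,x)+\frac{(x-y)^2}{2S}\Big|\le A_S\,S^{1/3}\log\Big(2+\frac{|x|+|y|}{S^{2/3}}\Big),
\]
and $P(A_S>\lambda)\le Ce^{-\lambda/C}$ for all $\lambda\ge 0$, with $C$ independent of $S$.
\end{lem}

\begin{prop}\label{grid}
For each $\eta>0$ there are integers $M,n$ with the following property. Put $\tau=ML\ell$ and
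\[
\Xi=\log\sup_{x_0\in I_L}\int_{I_L^n}\prod_{i=1}^nZ\Big(\frac{(i-1)\tau}n,x_{i-1};\frac{i\tau}n,x_i\Big)\,dx_1\cdots dx_n .
\]
Then, for all large $L$ and all $\lambda\ge0$,
\[
E[\Xi]\le-\Big(\frac34-\eta\Big)\frac\tau L,\qquad P(|\Xi|>\lambda\ell)\le Ce^{-\lambda/C}.
\]
\end{prop}

\begin{prop}\label{strip}
Let $K,\delta>0$ and $\hat Z(r,y;s,x)=e^{3(s-r)/(4L)}Z^{I_L}(r,y;s,x)$. There are times $T=T_L$ with $T/L^2\to K$, and events $\E=\E_L\in\sigma(\xi)$ with $P(\E)\to1$, such that for all large $L$:
\begin{enumerate}[(a)]
\item $\|1_\E\hat Z(r,y;s,x)\|_4\le e^{\delta L}\big(1+p_{s-r}(x-y)\big)$ for $0\le r<s\le T$ and $x,y\in I_L$;
\item on $\E$, $\int_J\hat Z(0,y;T,x)\,dx\ge e^{-\delta L}$ for all $y\in J$.
\end{enumerate}
\end{prop}

\subsection{Separating the two noises}

Let $D$ be either $[0,\infty)\times\R$ or a moving strip $\{(s,x):s\ge0,\ |x-x_0-cs|<L/2\}$. Let $p^D$ be the transition density of Brownian motion killed on leaving $D$. For $a'\in\R$ and $b,\gamma>0$, consider
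\begin{equation}\label{two}
\partial_sw=\tfrac12\Delta w+a'w-bw^2+w\,\xi+\sqrt{\gamma w}\,\zeta\ \text{ in }D,\qquad w=0\ \text{ off }D .
\end{equation}
Here $\xi$ and $\zeta$ are independent white noises for a common filtration $(\F_s)$. Solutions are understood in the mild sense with kernel $p^D$. They are nonnegative and continuous, and satisfy (\ref{mom}).

Every solution of (\ref{main}) solves (\ref{two}) on the line with $(a',b,\gamma)=(a,1,1/N)$. To see this, adjoin an independent white noise $\dot W'$ and put
\[
\xi=\cos\theta\,\dot W+\sin\theta\,\dot W',\qquad \zeta=\sin\theta\,\dot W-\cos\theta\,\dot W',\qquad \cos^2\theta=\frac{u}{u+1/N},
\]
with $\theta\in[0,\pi/2]$.

\begin{lem}\label{exist}
Equation (\ref{two}) has a solution for every bounded continuous $w_0\ge0$, assumed compactly supported inside the strip if $D$ is a strip. Two such equations can be solved on one filtered space with the same $\xi$ and with independent noises $\zeta^1,\zeta^2$.
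\end{lem}

\begin{proof}
This is the usual construction \cite{Shi,Tri}. Replace $w^2$ by $w(w\wedge j)$ and $\sqrt w$ by $w/\sqrt{w+1/j}$. The coefficients are now Lipschitz and vanish at $0$, so there are nonnegative strong solutions, for both equations at once. The drift is at most $a'w$, so Burkholder's and Gronwall's inequalities give (\ref{mom}) uniformly in $j$. Kolmogorov's criterion gives joint tightness of the solutions and the noises. Any limit point is as required.
\end{proof}

Let $G$ be the fundamental solution of $\partial_sG=\frac12\Delta G+a'G+G\xi$ in $D$, and put $\G_s=\F_s\vee\sigma(\xi)$. The next lemma allows us to condition on the whole environment.

\begin{lem}\label{duh}
The noise $\zeta$ is a white noise for $(\G_s)$. For $r<s$ and $x\in\R$, almost surely,
\begin{align}
w(s,x)={}&\int G(r,y;s,x)w(r,y)\,dy-b\int_r^s\!\!\int G(q,y;s,x)w(q,y)^2\,dy\,dq\notag\\
&+\int_r^s\!\!\int G(q,y;s,x)\sqrt{\gamma w(q,y)}\,\zeta(dq,dy),\label{duhamel}
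\end{align}
where the last integral is taken in the filtration $(\G_s)$.
\end{lem}

\begin{proof}
The increments of $\xi$ after time $s$, the increments of $\zeta$ after time $s$, and $\F_s$ are mutually independent. This proves the first claim.

Call the right side of (\ref{duhamel}) $\tilde w(s,x)$. Since $G(q,y;s,x)$ is independent of $\F_q$, each term is bounded in $L^2(P)$, uniformly in $x$ and in bounded $s$. With $\bar p(r,y;s,x)=e^{a'(s-r)}p^D(r,y;s,x)$ we have
\[
G(r,y;s,x)=\bar p(r,y;s,x)+\int_r^s\!\!\int\bar p(q,z;s,x)G(r,y;q,z)\,\xi(dq,dz).
\]
Insert this in the three terms of $\tilde w$ and exchange the order of integration. For the first two terms, this is the stochastic Fubini theorem. For the third, It\^o's isometry reduces the exchange, and adaptedness to $(\F_s)$, to the case where $\sqrt{\gamma w}$ is replaced by $H1_{(q_1,q_2]\times A}$ with $H$ bounded and $\F_{q_1}$-measurable. Then $H$ factors out, and what remains is Fubini's theorem for Wiener integrals against two independent noises.

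Comparing the result with the mild equation for $w$, we get
\[
(w-\tilde w)(s,x)=\int_r^s\!\!\int\bar p(q,z;s,x)(w-\tilde w)(q,z)\,\xi(dq,dz).
\]
Gronwall's inequality in $L^2(P)$ gives $w=\tilde w$.
\end{proof}

\subsection{The upper bound}

Let $u$ solve (\ref{main}), and put
\[
U(s,x)=e^{vx}u(s,x+vs),\qquad F(s)=\log\int U(s,x)\,dx .
\]
Assumption A implies that $F(0)$ is finite. The quantity $F(s)/v$ will serve as the position of the bulk in the moving frame.

\begin{lem}\label{three}
For $0\le r<s$ and $x\in\R$:
\begin{enumerate}[(a)]
\item $E[U(s,x)\mid\G_r]\le\int U(r,y)Z_v(r,y;s,x)\,dy$, and $E[e^{F(s)}\mid\F_r]\le e^{F(r)+(s-r)/24}$;
\item $E[U(r+1,x)\mid\F_r]\le e^{a+vx}$;
\item if $s\ge r+1$, then $P(R_s>vs+x\mid\F_r)\le CNe^{F(r)-vx+(s-r)/24}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from (\ref{duhamel}), since $G(r,y+vr;s,x+vs)=e^{-v(x-y)}Z_v(r,y;s,x)$.

For (b), let $h>0$ and consider $q^2e^{-aq}\la u_{r+q},p_{1+h-q}(x-\cdot)\ra$ for $q\in[0,1]$. Its drift is
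\[
e^{-aq}\la 2qu_{r+q}-q^2u_{r+q}^2,\;p_{1+h-q}(x-\cdot)\ra\le1 .
\]
Letting $h\to0$ gives $E[u(r+1,x)\mid\F_r]\le e^a$.

For (c), let $\phi\ge0$ be smooth with compact support in $(z,\infty)$. Let $f$ solve $\partial_qf=\frac12\Delta f+af-f^2$ with $f_0=\phi$. The maximum principle gives $f\le a+1/q$ everywhere, and $f\le a+3/(z-y)^2$ for $y<z$. A second application gives
\[
f(q,y)\le(a+3)e^{v(y-z+1)+(a+v^2/2)q}\qquad\text{for }y\le z-1 .
\]
Hence $f(1,y)\le Ce^{v(y-z)}$ for all $y$, with $C$ independent of $\phi$. By It\^o's formula, $\exp(-2N\la u_{r+q},f_{1-q}\ra)$ is a submartingale. Letting $\phi\uparrow\infty$ on $(z,\infty)$, we obtain
\[
P(R_{r+1}>z\mid\F_r)\le CN\int e^{v(y-z)}u(r,y)\,dy .
\]
This is (c) for $s=r+1$. The general case follows by (a).
\end{proof}

Fix $\eta\in(0,1/4)$ and put
\[
L=(1+2\eta)\frac{\log N}v,\qquad \alpha=\eta\,\frac{\log N}v,\qquad I=[-\alpha,L-\alpha].
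\]
Let $\tau$ and $n$ be given by Proposition \ref{grid}.

\begin{lem}\label{step}
Let $N$ be large and $r\ge0$. On $\{F(r)>-\infty\}$, the variable $\Gamma=\max\{F(r+\tau+1)-F(r),-L\}$ satisfies
\[
E[\Gamma\mid\F_r]\le-\Big(\frac34-2\eta\Big)\frac{\tau+1}L,\qquad E[\Gamma^2\mid\F_r]\le CL^3 .
\]
\end{lem}

\begin{proof}
The second bound follows from Lemma \ref{three}(a), since $\tau\le CL^{3/2}$.

For the first, condition on $\F_r$ and translate the moving frame by $F(r)/v$. This replaces $U$ by $e^{-F(r)}U(r+\cdot,\cdot+F(r)/v)$. It preserves the law of the future noise and all the estimates of Lemma \ref{three}. So we may assume that $r=0$ and $F(0)=0$. Put
\[
s_i=1+i\tau/n\quad(0\le i\le n),\qquad \omega(y)=\exp\big(L^{3/5}+L^{-2/5}|y|\big).
\]
Define $\phi_n=1$ and, going backwards,
\[
\phi_i(y)=\int_IZ_v(s_i,y;s_{i+1},x)\phi_{i+1}(x)\,dx .
\]
These functions are $\sigma(\xi)$-measurable, and $\Xi=\log\sup_I\phi_0$ has the law in Proposition \ref{grid}. Put $X_i=\la U(s_i),1_I\phi_i\ra$. Each of the following five statements fails with probability at most $CL^{-10}$.

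\begin{enumerate}[1)]
\item For all $y$, $\int Z_v(q,y;q',x)\,dx\le\omega(y)$ whenever $(q,q')=(s_i,s_n)$ with $i<n$, or $(q,q')=(1,s_i-1)$ with $i\ge1$.

Indeed, $q'-q$ is of order $L^{3/2}$. Lemma \ref{unif} and $\log(2+z)\le1+z$ bound the integral by $CL\exp(C(1+A^2)L^{1/2}+CAL^{-1/2}|y|)$. We may take $A\le(\log L)^2$.

\item For all $i$, $\int_{-\infty}^{-\alpha}U(s_i,y)\omega(y)\,dy\le N^{-\eta/2}$.

By Lemma \ref{three}(b), this integral has mean at most $N^{-3\eta/4}$.

\item $e^{F(1)}\le L^{10}$, and $U(1,\cdot)$ vanishes to the right of $I$.

This follows from Lemma \ref{three}(a),(c), because $Ne^{-v(L-\alpha)}=N^{-\eta}$.

\item For $i\ge1$, $e^{F(s_i-1)}\le L^{10}\iint U(1,y)Z_v(1,y;s_i-1,x)\,dx\,dy$.

\item For $i<n$, $X_{i+1}\le L^{10}\la U(s_i),\phi_i\ra$.
\end{enumerate}
The last two statements are Markov's inequality, applied conditionally on $\G_1$ and $\G_{s_i}$ with Lemma \ref{three}(a).

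Statements 1)--4) imply $F(s_i-1)\le3L^{3/5}$ for all $i\ge1$. By Lemma \ref{three}(c), outside a further event of probability at most $CN^{-\eta}e^{3L^{3/5}}$, every $U(s_i,\cdot)$ vanishes to the right of $I$. Since $\phi_i\le\omega$ by 1), statements 2) and 5) then give
\[
X_{i+1}\le L^{10}(X_i+N^{-\eta/2}),\qquad e^{F(s_n)}\le X_n+N^{-\eta/2}.
\]
Also $X_0\le L^{10}e^\Xi$ by 3). Therefore, with probability at least $1-CL^{-10}$,
\[
\Gamma\le C\log L+\max\{\Xi,-L/C\}.
\]
By the Cauchy--Schwarz inequality, the exceptional event contributes $o(1)$ to the mean. The tail bound for $\Xi$ now gives $E[\Gamma]\le E[\Xi]+C\log L$. This proves the lemma, because $\tau/L=M\ell$ is of order $L^{1/2}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm}]
Let $t_k=k(\tau+1)$. If $F(t_k)=-\infty$, then $F(t_j)=-\infty$ for all $j\ge k$. Lemma \ref{step} and the strong law for martingales thus give
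\[
\limsup_{k\to\infty}\frac{F(t_k)}{t_k}\le-\frac{3/4-2\eta}L\qquad\text{a.s.}
\]
Given $t\ge1$, choose $k$ with $t_k+1\le t<t_{k+1}+1$. By Lemma \ref{three}(c), $R_t\le vt+F(t_k)/v+\sqrt t$ with probability tending to $1$. Hence
\[
\lim_{t\to\infty}P\Big(\frac{R_t}t>v-\frac{3/4-3\eta}{(1+2\eta)\log N}\Big)=0 .
\]
Since $\eta$ is arbitrary, the upper bound follows.
\end{proof}

\subsection{The lower bound}

We compare $u$ with smaller processes by means of Laplace functionals. Let $w$ be a nonnegative continuous adapted process that satisfies (\ref{mom}) and has deterministic $w_0$. We call $w$ a \emph{subsolution} if, for every Schwartz function $\psi\ge0$,
\[
\la w_s,\psi\ra-\int_0^s\Big(\la w_q,\tfrac12\Delta\psi+a\psi\ra-\la w_q^2,\psi\ra\Big)dq
\]
is the sum of a non-increasing process and a continuous martingale with quadratic variation $\int_0^s\la w_q/N+w_q^2,\psi^2\ra\,dq$.

Fix a continuous $\phi\ge0$ with compact support. Let $Y$ solve (\ref{two}) on the line with $(a',b,\gamma)=(a,\frac1{2N},2)$ and $Y_0=\phi$. Put
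\[
\Psi_t(f)=E\big[e^{-\la f,Y_t\ra}\big].
\]
This is non-increasing in $f\ge0$.

\begin{lem}\label{dual}
If $w$ is a subsolution, then $\Psi_t(w_0)\le E[\Psi_{t-s}(w_s)]$ for $0\le s\le t$. Equality holds if $w$ solves (\ref{main}). In particular $E[e^{-\la u_t,\phi\ra}]=\Psi_t(u_0)$.
\end{lem}

\begin{proof}
Take $w$ and $Y$ independent. Since $E[Y_r]\le e^{ar}P_r\phi$ and (\ref{mom}) holds, all moments of $Y_r(x)$ decay faster than exponentially in $x$, uniformly in $r\le t$. For $h>0$ put
\[
g(q,r)=E\big[e^{-\la w_q,P_hY_r\ra}\big].
\]
Apply It\^o's formula to $w$ with test function $P_hY_r$, and to $Y$ with test function $P_hw_q$. We find that $g(q',r)-g(q,r)\ge\int_q^{q'}g_1(z,r)\,dz$ for $q<q'$, and that $\partial_rg=g_2$, for continuous functions $g_1,g_2$. The terms containing $\frac12\Delta+a$ cancel in the difference, which is
\begin{align*}
(g_1-g_2)(q,r)=E\Big[e^{-\la w_q,P_hY_r\ra}\Big(&\la w_q^2,P_hY_r\ra-\la(P_hw_q)^2,Y_r\ra\\
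&+\tfrac1{2N}\big(\la w_q,(P_hY_r)^2\ra-\la P_hw_q,Y_r^2\ra\big)\\
&+\tfrac12\big(\la w_q^2,(P_hY_r)^2\ra-\la(P_hw_q)^2,Y_r^2\ra\big)\Big)\Big].
\end{align*}
By continuity, independence and the moment bounds, this tends to $0$ as $h\to0$, boundedly in $q,r\le t$. Riemann sums along the line $q+r=t$ give
\[
g(s,t-s)-g(0,t)\ge\int_0^s(g_1-g_2)(q,t-q)\,dq .
\]
Now let $h\to0$. For a solution, all the inequalities are equalities.
\end{proof}

Fix $\kappa>3/4$ and $\eta\in(0,1)$ with $\kappa(1-\eta)>3/4$. In this subsection we put
\[
L=(1-\eta)\frac{\log N}v,\qquad m=N^{-1/2},\qquad \delta=\frac{\eta v}{30},\qquad c_0=v-\frac\kappa{\log N}.
\]
Let $K$ be a large constant, and let $T\sim KL^2$ be given by Proposition \ref{strip}. For each of the three speeds $c\in\{c_0,\,c_0\pm2L/T\}$, put
\[
a_c=\frac1{24}+\frac{c^2}2+\frac3{4L}+\frac{2\delta L}T .
\]
Then $\liminf_{N}L(a-a_c)\ge\kappa(1-\eta)-\frac34-2(v+\delta)/K$. We take $K$ so large that this is positive. For large $N$ we then have $a_c\le a$ and $0<c<v$.

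The next lemma shows that a mass of order $m$ can be carried along a strip at any of these speeds.

\begin{lem}\label{carry}
Let $w$ solve (\ref{two}) in $D=\{|x-cs|<L/2\}$ with $(a',b,\gamma)=(a_c,2,1/N)$. Suppose that $w_0$ is supported in $J$ and has mass $m/4$. Then
\[
P\big(\la w_T,1_{cT+J}\ra\ge m\big)\to1\qquad(N\to\infty),
\]
uniformly in $w_0$ and in the choice of solution.
\end{lem}

\begin{proof}
We use the coordinate $x-cs$. By (Z2), the fundamental solution becomes
\[
G(r,y;s,x)=e^{-c(x-y)}e^{2\delta L(s-r)/T}\hat Z(r,y;s,x),
\]
where $\hat Z$ is built from the sheared noise. Let $\E$ be the corresponding event of Proposition \ref{strip}. Put
\[
\bar w(s,x)=\int w_0(y)G(0,y;s,x)\,dy,\qquad \chi(s,x)=\int_JG(s,x;T,x')\,dx' .
\]
By Lemma \ref{duh}, $\la w_T,1_J\ra=\la w_0,\chi(0,\cdot)\ra-V_1+V_2$, where
\[
V_1=2\int_0^T\!\!\int\chi w^2\,dx\,ds,\qquad V_2=N^{-1/2}\int_0^T\!\!\int\chi\sqrt w\,d\zeta .
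\]
On $\E$, the first term is at least $\frac m4e^{\delta L-v}\ge3m$. It remains to show that $V_1\le m$ and $|V_2|\le m$ with probability tending to $1$.

Formula (\ref{duhamel}) gives $E[w\mid\xi]\le\bar w$. It also shows that $0\le w\le\bar w+(\text{stochastic integral})$, whence
\[
E[w(s,x)^2\mid\xi]\le2\bar w(s,x)^2+\frac2N\int_0^s\!\!\int G(r,y;s,x)^2\bar w(r,y)\,dy\,dr .
\]
By Proposition \ref{strip}(a) and Minkowski's inequality,
\begin{gather*}
\|1_\E G\|_4\le e^{3\delta L}e^{-c(x-y)}\big(1+p_{s-r}(x-y)\big),\qquad \|1_\E\chi\|_4\le Ce^{3\delta L}e^{cx},\\
\|1_\E\bar w\|_4\le Ce^{3\delta L}e^{-cx}\big(m+P_sw_0(x)\big).
\end{gather*}
On $I_L$ we have $e^{|cx|}\le\rho:=N^{(1-\eta)/2}$. Also $\int p_s^2\,dx\le s^{-1/2}$ and $\int(P_sw_0)^2dx\le m^2s^{-1/2}$, so the space-time integrals cost only a power of $L$. Each integrand contains at most four kernels. H\"older's inequality therefore gives, for large $N$,
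\begin{align*}
E[V_1;\E]&\le e^{13\delta L}\Big(m^2\rho+\frac{m\rho^2}N\Big)\le2e^{13\delta L}N^{-\eta/2}\,m,\\
E[V_2^2;\E]&\le e^{13\delta L}\,\frac{m\rho}N=e^{13\delta L}N^{-\eta/2}\,m^2 .
\end{align*}
Since $e^{13\delta L}\le N^{13\eta/30}$, Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm}]
For $n\ge0$ and $j\equiv n\pmod2$, define the box
\[
\mathcal B_{n,j}=\{(s,x):nT\le s\le(n+1)T,\ |x-c_0s-2Lj|<2L\}.
\]
Its \emph{entrances} are the two points $c_0nT+(2j\pm1)L$, and its \emph{exits} are the two points $c_0(n+1)T+(2j\pm1)L$. Boxes with the same $n$ are disjoint. One exit of $\mathcal B_{n,j}$ is an entrance of $\mathcal B_{n+1,j-1}$, and the other is an entrance of $\mathcal B_{n+1,j+1}$. We say that a continuous $f\ge0$ \emph{occupies} a box if $\la f,1_{z+J}\ra\ge m$ for one of its entrances $z$.

Suppose that $f$ occupies $\mathcal B_{n,j}$ for all $j$ in a finite set $A$. We construct a subsolution on $[nT,(n+1)T]$ that starts below $f$. In each of these boxes, choose a continuous $f'\le f$ of mass $m/2$, supported in $z+J$ for an entrance $z$. Join $z$ to the two exits by strips of width $L$. They lie inside the box, and their speeds are among $c_0$ and $c_0\pm2L/T$. In these strips, start two processes $w^1,w^2$ as in Lemma \ref{carry}, each from $f'/2$. They have the same $\xi$ and independent $\zeta^1,\zeta^2$. Take the pairs in different boxes independent, and let $w$ be the sum of all these processes.

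We check that $w$ is a subsolution. The boxes are disjoint and the two processes in a box share $\xi$, so the noise of $w$ has variance density $w/N+w^2$. The drift is small enough because $a_c\le a$ and
\[
2(w^1)^2+2(w^2)^2\ge(w^1+w^2)^2 .
\]
Finally, killing at the boundary contributes a non-increasing process. To see this, test the mild equation on a short interval $[s,s']$ against $\psi\ge0$. The function $\psi_q=\int p^D(q,\cdot\,;s',x)\psi(x)\,dx$ is at most $P_{s'-q}\psi$, and it tends boundedly to $\psi$ inside the strip as $s'-q\to0$. Summing over a partition and letting its mesh tend to $0$ gives the claim.

Let $p<1$ be fixed. By Lemma \ref{carry}, if $N$ is large then, independently for each $j\in A$ and with probability at least $p$, the function $w_{(n+1)T}$ occupies both $\mathcal B_{n+1,j-1}$ and $\mathcal B_{n+1,j+1}$.

Now fix an integer $\bar n$. For $n\le\bar n$, put
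\[
\Phi_n(A)=\sup\{\Psi_{(\bar n-n)T}(f):f\text{ occupies }\mathcal B_{n,j}\text{ for all }j\in A\}.
\]
This is non-increasing in $A$. Lemma \ref{dual} and the construction above give
\[
\Phi_n(A)\le E[\Phi_{n+1}(A')].
\]
Here $A'$ is obtained from $A$ by one step of oriented site percolation: each $j\in A$ is retained independently with probability $p$, and is then replaced by $j\pm1$.

Let $(A_n)$ be this percolation process, started from $k$ consecutive sites whose boxes $u_0$ occupies. For large $N$, Assumption A provides such sites for every $k$. We choose $p$ so close to $1$ that the extinction probability $\pi_k$ tends to $0$ as $k\to\infty$ \cite[Section 10]{Dur}.

There is $z_0$, independent of $\bar n$, such that all intervals $z+J$ at entrances that can be reached at level $\bar n$ lie strictly to the right of
\[
x_{\bar n}=(c_0T-2L)\bar n-z_0 .
\]
Choose $\phi$ supported in $(x_{\bar n},\infty)$ and equal to $\lambda$ on these intervals. Then $\Phi_{\bar n}(A_{\bar n})\le e^{-\lambda m}$ unless $A_{\bar n}$ is empty. Hence
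\[
P(R_{\bar nT}\le x_{\bar n})\le E\big[e^{-\la u_{\bar nT},\phi\ra}\big]\le\Phi_0(A_0)\le\pi_k+e^{-\lambda m}.
\]
Letting $\lambda\to\infty$, we get $P(R_{\bar nT}\le x_{\bar n})\le\pi_k$.

For a general time $t\ge1$, choose $t'=\bar nT\in[t+1,t+T+1]$. Lemma \ref{three}(b) gives $E[e^{F(t)};R_t\le z]\le Ce^{v(z-vt)}$. Lemma \ref{three}(c) then gives
\[
P\big(R_t\le z,\ R_{t'}>z+v(t'-t)+\sqrt t\,\big)\le CNe^{T/24}e^{-v\sqrt t}.
\]
It follows that $\limsup_{t\to\infty}P(R_t\le(c_0-3L/T)t)\le\pi_k$ for every $k$, so this limit is $0$. Finally,
\[
c_0-\frac{3L}T=v-\Big(\kappa+\frac{3v}{K(1-\eta)}+o(1)\Big)\frac1{\log N}.
\]
We may take $\kappa$ close to $3/4$ and then $K$ large. This completes the proof.
\end{proof}

\section{Proofs of the facts on the linear equation}\label{facts}

We now prove Lemma \ref{unif} and Propositions \ref{grid} and \ref{strip}. Two more results on $Z$ are needed.
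\begin{enumerate}[(Z1)]
\setcounter{enumi}{3}
\item (\cite[Propositions 4.1 and 4.2]{CGH}, in a weakened form.) Uniformly in $S\ge1$,
\[
P\Big(\sup_{|x|\le S^{2/3}}|\log Z(0,0;S,x)|>\lambda S^{1/3}\Big)\le Ce^{-\lambda/C}.
\]
\item (\cite{Wu}.) As $L\to\infty$, the field $\ell^{-1}\log Z(L\ell r,Ly;L\ell s,Lx)$ converges in law, locally uniformly, to the directed landscape $\LL(r,y;s,x)$ of \cite{DOV}.
\end{enumerate}
The landscape is continuous and satisfies $\LL(r,y;s,x)=\max_z\{\LL(r,y;q,z)+\LL(q,z;s,x)\}$ for $r<q<s$.

\subsection{Two estimates for the polymer}

\begin{proof}[Proof of Lemma \ref{unif}]
Put $b=S^{2/3}$ and $z(y,x)=Z(0,y;S,x)$. For $x,y\in[0,b]$, total positivity gives
\[
\frac{z(y,b)\,z(b,x)}{z(b,b)}\le z(y,x)\le\frac{z(0,x)\,z(y,b)}{z(0,b)} .
\]
By (Z2) and (Z4), $S^{-1/3}\sup_{[0,b]^2}|\log z|$ has an exponential tail, uniformly in $S$. The field $H(y,x)=\log z(y,x)+(x-y)^2/(2S)$ is stationary. So $S^{-1/3}\sup|H|$ obeys a tail bound of the same form on every square $b(i,j)+[0,b]^2$. The lemma follows from a union bound, since for large $\lambda$
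\[
\sum_{i,j\in\Z}e^{-\lambda\log(2+|i|+|j|)/C}\le C'e^{-\lambda/C'}.\qedhere
\]
\end{proof}

\begin{lem}\label{trans}
Let $S\ge1$ and $\lambda>0$. Let $I$ be a compact interval and $I'$ its closed $\lambda S^{2/3}$-neighbourhood. With probability at least $1-Ce^{-\lambda^2/C}$,
\[
Z^{I'}(0,y;S,x)\ge\tfrac12Z(0,y;S,x)\qquad\text{for all }x,y\in I .
\]
\end{lem}

\begin{proof}
Write $Q=Q_{0,0}^{S,0}$ and $Z_*=Z(0,0;S,0)$. Fix $0\le r<s\le S$ and $\theta\in\R$. The quantity $Z_*Q[e^{\theta(B_s-B_r)}]$ is an integral against the Gaussian law of $(B_r,B_s)$ under the Brownian bridge. The integrand is $e^{\theta(B_s-B_r)}$ times a product of independent fields $Z/p$, one for each of the intervals $[0,r]$, $[r,s]$ and $[s,S]$.

The exponential factor shifts the mean of this Gaussian law by a deterministic amount, and multiplies its mass by at most $e^{\theta^2(s-r)/2}$. By (Z2), the shift does not change the joint law of the fields. Hence
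\[
Q[e^{\theta(B_s-B_r)}]\le e^{\theta^2(s-r)/2}Z_*'/Z_* ,
\]
where $Z_*'$ has the law of $Z_*$. Taking $\theta=\lambda S^{1/6}(s-r)^{-1/2}$, we obtain
\[
Q\big(B_s-B_r>\lambda S^{1/6}(s-r)^{1/2}\big)\le e^{-\lambda^2S^{1/3}/2}Z_*'/Z_* .
\]
By (Z4), the left side has mean at most $Ce^{-\lambda^2/C}$. The same holds for $-B$.

Thus, under the averaged measure, $q\mapsto S^{-2/3}B_{Sq}$ has sub-Gaussian increments of scale $|q-q'|^{1/2}$. Dyadic chaining gives
\[
E\big[Q(\max|B|>\lambda S^{2/3})\big]\le Ce^{-\lambda^2/C}.
\]
Apply this and Markov's inequality to the two polymers that start and end at an endpoint of $I$. With the stated probability, each of them leaves $I'$ with $Q$-probability at most $1/4$. Stochastic monotonicity (Z3) extends the bound to all $x,y\in I$.
\end{proof}

\subsection{The constant $3/4$}

Let $w>0$, let $M\ge3$ be an integer, let $h\le1$ be a power of $1/2$, and put $n=M/h$. Define
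\[
\Lambda_{M,h}(w)=\max_{x_0,\dots,x_n\in I_w}\ \sum_{i=1}^n\LL((i-1)h,x_{i-1};ih,x_i).
\]
Define $\Lambda^0_{M,h}(w)$ in the same way, with the constraint $x_0=x_n=0$. Both variables are integrable by Lemma \ref{unif} and (Z5), and both decrease when $h$ is halved. Denote their limits as $h\to0$ by $\Lambda_M(w)$ and $\Lambda^0_M(w)$.

\begin{lem}\label{const}
For $0<w<w'$ there is $C=C(w,w')$ such that, for all $M\ge3$,
\[
E[\Lambda_M^0(w)]\ge-\frac{3M}{4w}-C,\qquad E[\Lambda_M(w)]\le-\frac{3M}{4w'}+C .
\]
\end{lem}

\begin{proof}
We approximate $\LL$ by last passage percolation on $\Z^2$, with up-right paths and i.i.d.\ exponential weights of mean one. We omit the weight of the last vertex of a path. Let $\nu$ be a large power of $2$. Identify $(s,x)$ with the vertex $(\lfloor\nu s\rfloor+[x],\lfloor\nu s\rfloor-[x])$, where $[x]$ is $(2\nu)^{2/3}x$ rounded towards zero. Put
\[
H_\nu(r,y;s,x)=2^{-4/3}\nu^{-1/3}\big(\text{passage time}-4\nu(s-r)\big).
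\]
Let $H^w_\nu$ be the same quantity for paths that stay in the strip $|i-j|\le k/2$, where $k=4[w/2]\sim2^{5/3}\nu^{2/3}w$. We use three known results.
\begin{enumerate}[(L1)]
\item $H_\nu\to\LL$ in law, locally uniformly \cite{DV}.
\item $\sup_{x,y\in I_w}|H^w_\nu(0,y;1,x)|$ has an exponential tail, uniformly in large $\nu$ \cite[Theorem 4.2]{BGZ}.
\item For fixed $h$ and $\lambda$ and large $\nu$, the geodesic from $(0,0)$ to $(h,0)$ leaves $[-\lambda h^{2/3},\lambda h^{2/3}]$ with probability at most $Ce^{-\lambda/C}$, where $C$ does not depend on $h$ or $\lambda$ \cite{BSS,BGZ}.
\end{enumerate}

The strip consists of $k+1$ diagonals. The recursion for its passage times is the one for the times at which successive particles cross the $k+1$ bonds of the totally asymmetric exclusion process on $k$ sites, with entry and exit rates $1$. The stationary current of that process is $(k+2)/(4k+2)$ \cite{DEHP}. The asymptotic passage time per diagonal step is its reciprocal, $4-6/(k+2)$. Therefore, almost surely,
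\[
\lim_{M\to\infty}\frac{H^w_\nu(0,0;M,0)}M=g_\nu:=-\frac{6\nu}{2^{4/3}\nu^{1/3}(k+2)},
\]
and $g_\nu\to-3/(4w)$ as $\nu\to\infty$.

Let $\overline H_M$ and $\underline H_M$ be the maximum and the minimum of $H^w_\nu(0,y;M,x)$ over $x,y\in I_w$. Let $V_j=\sup_{x,y\in I_w}|H^w_\nu(j-1,y;j,x)|$. Any path between times $1$ and $M-1$ can be joined to prescribed endpoints, so
\[
\overline H_M-\underline H_M\le2(V_1+V_M).
\]
The maxima are subadditive and the minima are superadditive. By the subadditive ergodic theorem, $E[\underline H_M]\le Mg_\nu\le E[\overline H_M]$. With (L2), this gives
\begin{equation}\label{lpp}
Mg_\nu-C(w)\le E[\under H_M]\le E[\overline H_M]\le Mg_\nu+C(w).
\end{equation}
For fixed $M$, both variables are uniformly integrable in $\nu$, since they are bounded in absolute value by $V_1+\dots+V_M$.

A path in the strip lies in $I_w$ at the times $ih$. So $\underline H_M$ is at most the analogue of $\Lambda^0_{M,h}(w)$ for $H_\nu$. By (L1) and (\ref{lpp}), $E[\Lambda^0_{M,h}(w)]\ge-3M/(4w)-C$. Monotone convergence as $h\to0$ gives the first claim.

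For the second claim, consider the $2n$ geodesics from $((i-1)h,\pm w/2)$ to $(ih,\pm w/2)$, with equal signs. By (L3), they all stay in $I_{w'}$ with probability tending to $1$, as $\nu\to\infty$ and then $h\to0$. On that event, planarity keeps in $I_{w'}$ every geodesic between points of $I_w$ at consecutive times $(i-1)h$ and $ih$. The variable $\overline H_M$ for width $w'$ is then at least the analogue of $\Lambda_{M,h}(w)$ for $H_\nu$. Hence each of its limit points in law stochastically dominates $\Lambda_M(w)$. Now use (\ref{lpp}) for width $w'$.
\end{proof}

\subsection{The polymer in a strip}

\begin{proof}[Proof of Proposition \ref{grid}]
Apply Lemma \ref{const} with $w=1$. Choose $w'$ close to $1$, then $M$ large, and then $h$ small, so that
\[
E[\Lambda_{M,h}(1)]\le-\Big(\frac34-\frac\eta2\Big)M .
\]
Put $n=M/h$. Lemma \ref{unif} gives $|\Xi|\le C\ell(1+A^1+\dots+A^n)$, where the $A^i$ are copies of $A_{\tau/n}$. This proves the tail bound. By (Z5) and Laplace's method on the compact set $I_1^{n+1}$, the variable $\Xi/\ell$ converges in law to $\Lambda_{M,h}(1)$. The means converge as well, and $M\ell=\tau/L$.
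\end{proof}

\begin{proof}[Proof of Proposition \ref{strip}]
Put $\eta=\delta/(4K)$. We construct one event for each part and let $\E$ be their intersection.

(b) For an integer $M\ge3$, put $\tau'=ML\ell$ and
\[
\Xi'=\log\inf_{y\in J}\int_JZ^{I_L}(0,y;\tau',x)\,dx,\qquad \Xi''=\max\{\Xi',-L^{9/10}\}.
\]
We first bound the lower tail of $\Xi'$. Let $j\le L^{1/10}$ be a positive integer. Cut $[0,\tau']$ into $j^3$ intervals of length $S=\tau'/j^3$, so that $S^{2/3}\le CL/j^2$. On each interval, apply Lemma \ref{unif} with $A_S\le j$, and Lemma \ref{trans} with $I=J$. Outside an event of probability at most $Cj^3e^{-j/C}$, each interval has $\log Z^{I_L}\ge-C\ell$ for all endpoints in $J$. Hence
\[
P(\Xi'<-Cj^3\ell)\le Cj^3e^{-j/C}.
\]
The upper tail of $\Xi'$ is controlled by Lemma \ref{unif}. It follows that $\Xi''/\ell$ is bounded in $L^2(P)$, and that $P(\Xi''\ne\Xi')=o(L^{-1})$.

Next let $w<1$, and cut $[0,\tau']$ into $n=M/h$ equal intervals. By Lemma \ref{trans}, each of them has $Z^{I_L}\ge Z/2$ for all endpoints in $I_{wL}$, outside an event of probability at most
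\[
\frac{CM}h\exp\big(-(1-w)^2h^{-4/3}/C\big).
\]
This tends to $0$ with $h$. By (Z5) and Laplace's method, every limit point in law of $\Xi''/\ell$ thus stochastically dominates $\Lambda^0_M(w)$. Using Lemma \ref{const}, choose $w$ close to $1$ and then $M$ large, so that for all large $L$
\[
E[\Xi'']\ge-\Big(\frac34+\eta\Big)\frac{\tau'}L .
\]
Let $T=\tau'\lceil KL^2/\tau'\rceil$. By the Chapman--Kolmogorov equation, $\log\inf_{y\in J}\int_JZ^{I_L}(0,y;T,x)\,dx$ is at least a sum of $T/\tau'=O(L^{1/2})$ independent copies of $\Xi'$. With probability tending to $1$, each copy equals its truncation. The sum of the truncations has variance $O(L^{3/2})$. So, with probability tending to $1$, the sum is at least
\[
-\Big(\frac34+\eta\Big)\frac TL-L^{4/5}\ge-\frac{3T}{4L}-\delta L .
\]

(a) Let $\tau$ be given by Proposition \ref{grid}, and let $\Xi_j$ be the copy of $\Xi$ on $[j\tau,(j+1)\tau]$. By Kolmogorov's inequality, with probability tending to $1$, every sum of consecutive variables $\Xi_j-E[\Xi]$ with $0\le j\le T/\tau$ is at most $L^{4/5}$.

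By Lemma \ref{unif} and a union bound, with probability tending to $1$ we also have $\log Z(r,y;s,x)\le L^{3/5}$ for all $x,y\in I_L$ and all $r,s\in(\Z\cup\tau\Z)\cap[0,T]$ with $1\le s-r\le3\tau$.

Suppose that both events occur, and let $r<s$ be integers in $[0,T]$. If $s-r>3\tau$, split $[r,s]$ into full blocks $[j\tau,(j+1)\tau]$ and two end pieces with lengths in $[1,2\tau]$. Otherwise, leave it as one piece. In both cases, for $x,y\in I_L$,
\begin{equation}\label{int}
Z^{I_L}(r,y;s,x)\le\exp\Big(-\Big(\frac34-\eta\Big)\frac{s-r}L+CL^{4/5}\Big)\le\exp\Big(-\frac{3(s-r)}{4L}+\frac{\delta L}2\Big).
\end{equation}

For real $r<s$ with $s-r\le3$, part (a) follows from (Z1). If $s-r>3$, put $r'=\lfloor r\rfloor+1$ and $s'=\lceil s\rceil-1$. Then
\[
Z^{I_L}(r,y;s,x)\le\int Z(r,y;r',y')\,dy'\cdot\sup_{y',x'\in I_L}Z^{I_L}(r',y';s',x')\cdot\int Z(s',x';s,x)\,dx' .
\]
The two integrals are independent and bounded in $L^4(P)$ by (Z1). The middle factor is bounded by (\ref{int}). This proves (a).
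\end{proof}

\begin{thebibliography}{99}
\bibitem{ACS} A. Aggarwal, I. Corwin and D. Schmid. Periodic directed landscape. arXiv:2607.18104.
\bibitem{AJRS} T. Alberts, C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen. The Green's function of the parabolic Anderson model and the continuum directed polymer. arXiv:2208.11255.
\bibitem{ACQ} G. Amir, I. Corwin and J. Quastel. Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions. \emph{Comm. Pure Appl. Math.} 64 (2011).
\bibitem{Bar} G. Barraquand. Integral formulas for two-layer Schur and Whittaker processes. Preprint (2024).
\bibitem{BGZ} R. Basu, S. Ganguly and L. Zhang. Temporal correlation in last passage percolation with flat initial condition via Brownian comparison. \emph{Comm. Math. Phys.} 383 (2021).
\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly. Last passage percolation with a defect line and the solution of the slow bond problem. arXiv:1408.3464.
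\bibitem{BG} J. B\'erard and J.-B. Gou\'er\'e. Brunet--Derrida behavior of branching-selection particle systems on the line. \emph{Comm. Math. Phys.} 298 (2010).
\bibitem{BD} \'E. Brunet and B. Derrida. Shift in the velocity of a front due to a cutoff. \emph{Phys. Rev. E} 56 (1997).
\bibitem{BDMM} \'E. Brunet, B. Derrida, A. H. Mueller and S. Munier. Phenomenological theory giving the full statistics of the position of fluctuating pulled fronts. \emph{Phys. Rev. E} 73 (2006).
\bibitem{CRZ} Z.-Q. Chen, Y.-X. Ren and G. Zhao. Persistence and local extinction for superprocesses in random environments. arXiv:2604.20094.
\bibitem{CGH} I. Corwin, P. Ghosal and A. Hammond. KPZ equation correlations in time. \emph{Ann. Probab.} 49 (2021).
\bibitem{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).
\bibitem{DV} D. Dauvergne and B. Vir\'ag. The scaling limit of the longest increasing subsequence. arXiv:2104.08210.
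\bibitem{DZ} D. Dauvergne and L. Zhang. The directed landscape in half-space. arXiv:2604.10020.
\bibitem{DEHP} B. Derrida, M. R. Evans, V. Hakim and V. Pasquier. Exact solution of a 1D asymmetric exclusion model using a matrix formulation. \emph{J. Phys. A} 26 (1993).
\bibitem{Dur} R. Durrett. Oriented percolation in two dimensions. \emph{Ann. Probab.} 12 (1984).
\bibitem{HXX} J. Hong, J. Xiong and W. Xu. A phase transition and critical persistence for superprocesses in random environments. arXiv:2611.36845.
\bibitem{HT} P. Horridge and R. Tribe. On stationary distributions for the KPP equation with branching noise. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 40 (2004).
\bibitem{Kli} S. Kliem. Right marker speeds of solutions to the KPP equation with noise. arXiv:1806.05915.
\bibitem{KM} J. Krug and P. Meakin. Universal finite-size effects in the rate of growth processes. \emph{J. Phys. A} 23 (1990).
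\bibitem{Mai} P. Maillard. Speed and fluctuations of $N$-particle branching Brownian motion with spatial selection. \emph{Probab. Theory Related Fields} 166 (2016).
\bibitem{MMQ} C. Mueller, L. Mytnik and J. Quastel. Effect of noise on front propagation in reaction-diffusion equations of KPP type. \emph{Invent. Math.} 184 (2011).
\bibitem{MT} C. Mueller and R. Tribe. A phase transition for a stochastic PDE related to the contact process. \emph{Probab. Theory Related Fields} 100 (1994).
\bibitem{Myt} L. Mytnik. Superprocesses in random environments. \emph{Ann. Probab.} 24 (1996).
\bibitem{Nak} M. Nakashima. Branching random walks in random environment and super-Brownian motion in random environment. arXiv:1304.6140.
\bibitem{PN} Pathwise nonuniqueness among nonnegative solutions to the density SPDE of super-Brownian motion. arXiv:2612.17220.
\bibitem{Shi} T. Shiga. Two contrasting properties of solutions for one-dimensional stochastic partial differential equations. \emph{Canad. J. Math.} 46 (1994).
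\bibitem{Tri} R. Tribe. A travelling wave solution to the Kolmogorov equation with noise. \emph{Stochastics Stochastics Rep.} 56 (1996).
\bibitem{TRCS} G. Tripathy, A. Rocco, J. Casademunt and W. van Saarloos. The universality class of fluctuating pulled fronts. \emph{Phys. Rev. Lett.} 86 (2001).
\bibitem{Wu} X. Wu. The KPZ equation and the directed landscape. arXiv:2301.00547.
\end{thebibliography}

\end{document}
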